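\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Effective bounds for singularities of Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we prove an effective form of M\textsuperscript{c}Kernan's conjecture for Fano fibrations of bounded Gorenstein index.
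Let $X\to Z$ be a Fano fibration of relative dimension $d$.
Our first result says that if $X$ is smooth and $K_Z$ is $\qq$-Cartier, then $Z$ is $\delta$-lc for $\delta=(d+1)^{-10(d+1)^2}$, whatever the dimension of $Z$.
We deduce it from an explicit bound for the denominators of the discriminant b-divisor.
Then, we extend this bound to all klt Fano fibrations, in terms of $d$, the index of $K_X$, and the degree of the general fiber.
Finally, we show that the largest denominator that occurs for smooth $X$ is $\exp(d^{2+o(1)})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fano fibrations are one of the two expected outcomes of the minimal model program.
To argue by induction along such a fibration $\pi\colon X\to Z$, one needs to control its multiple fibers and the singularities of its base.
Both are recorded by one function.
For a prime divisor $D$ over $Z$, let $a_\pi(D)$ be the log canonical threshold of the pull-back of $D$, computed over the generic point of $D$ (Definition~\ref{def:disc}).
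The numbers $1-a_\pi(D)$ are the coefficients of the \emph{discriminant b-divisor} of $\pi$.
If $K_Z$ is $\qq$-Cartier, then $a_\pi(D)$ is a lower bound for the log discrepancy of $D$.
If $D$ lies on $Z$, then $1/a_\pi(D)$ is an upper bound for the multiplicities of the fiber over its generic point.

M\textsuperscript{c}Kernan conjectured that the base of an $\epsilon$-lc Mori fiber space is $\delta$-lc, where $\delta>0$ only depends on $\epsilon$ and the dimension.
Shokurov proposed a stronger version for the discriminant.
For terminal threefolds, sharp results are due to Mori and Prokhorov~\cite{MP08,MP09}.
The toric case was treated in~\cite{AB14,BC21}, and the case of bounded general log fibers in~\cite{Bir16}.
In~\cite{Bir23}, Birkar proved both conjectures, with $\delta$ depending only on $\epsilon$ and the relative dimension $d$.
The related conjectures on klt complements and on Cartier divisors on the base are the subject of~\cite{OAI26a,OAI26b}.

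Birkar's proof uses the boundedness of Fano varieties and gives no value for $\delta$.
This leaves the problem of finding one.
Explicit values are known for conic bundles (see, e.g.,~\cite{HJL22}) and for toric fibrations, where the right order is $\epsilon^{2^d}$~\cite{Che23}.
For anticanonical volumes in a fixed dimension, the optimal power of $\epsilon$ was found in~\cite{BDY26}.
We know of no explicit value of $\delta$ for non-toric fibrations of arbitrary relative dimension, even when $X$ is smooth.
In this article, we solve this problem for fibrations of bounded Gorenstein index.
We set
\[
N(d,r):=r^{2d+2}(d+1)^{10(d+1)^2}.
\]

\begin{introthm}\label{thm1}
Let $\pi\colon X\to Z$ be a Fano fibration whose general fiber is smooth of dimension $d$.
Assume that $rK_X$ is Cartier, and let $\delta=1/N(d,r)$.
Then, the following statements hold:
\begin{enumerate}
\item $a_\pi(D)\geq\delta$ for every prime divisor $D$ over $Z$,
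\item if $K_Z$ is $\qq$-Cartier, then $Z$ is $\delta$-lc, and
\item the components of the fibers over codimension one points of $Z$ have multiplicity at most $N(d,r)$.
\end{enumerate}
In particular, this applies with $r=1$ whenever $X$ is smooth.
\end{introthm}

The constant is singly exponential in $d$ and does not involve the dimension of $Z$.
We prove that $a_\pi(D)$ is not too small by bounding its denominator.

\begin{introthm}\label{thm2}
In the setting of Theorem~\ref{thm1}, every $a_\pi(D)$ is a positive rational number with denominator at most $N(d,r)$.
\end{introthm}

The method also applies to singular general fibers.
In this case, their degree enters the bound.

\begin{introthm}\label{thm3}
Let $\pi\colon X\to Z$ be a Fano fibration with general fiber $F$ of dimension $d$.
Assume that $rK_X$ is Cartier.
Then, the conclusions of Theorems~\ref{thm1} and~\ref{thm2} hold with $N(d,r)$ replaced by
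\[
\left(r^{d+1}(d+1)^{5d+2}(-K_F)^d\right)^{4d+8}.
\]
\end{introthm}

It is natural to ask how far these bounds are from the truth.
Our last theorem shows that the exponent in Theorem~\ref{thm2} is correct up to a factor of order $\log d$.
It also shows that $\delta$ must decay at least exponentially.

\begin{introthm}\label{thm4}
Let $d\geq 9$.
\begin{enumerate}
\item There is a Fano fibration $\pi\colon X\to Z$ of relative dimension $d$, with $X$ and $Z$ smooth, for which some $a_\pi(D)$ has denominator at least $2^{(d-9)^2/32}$.
Hence, the largest denominator that occurs for smooth $X$ is $\exp(d^{2+o(1)})$.
\item There is a Fano fibration $\pi\colon X\to\mathbb{A}^1$ with $K_X$ Cartier and smooth general fiber of dimension $d$, for which $a_\pi(0)=2^{1-\lfloor d/2\rfloor}$.
\end{enumerate}
\end{introthm}

We do not determine the exact growth of the optimal $\delta$.
Nor do we treat $\epsilon$-lc varieties of unbounded index.

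The proofs rely on an idea of Fujino and Mori~\cite{FM00}.
For a Calabi--Yau fibration, they bound denominators in the canonical bundle formula by the middle Betti number of a cyclic cover of the fiber (see also~\cite{Flo13} for rational fibers).
A Fano fibration carries no preferred pluricanonical form, so there is no preferred cover.
A general member of a free system $|-mK_X|$ would provide one, but the effective bounds for $m$ depend on $\dim X$.
Our main step, Theorem~\ref{thm:form}, produces for each $D$ a rational pluricanonical form of weight $r(d+2)!$ which computes $a_\pi(D)$.
To find it, we work with anticanonical sections that may have poles, of order at most twice the log discrepancy.
The second ingredient is a singly exponential bound for the degree of a smooth fiber, as the bound of~\cite{KMM92} is doubly exponential.
We obtain it from the klt singularity at the vertex of the anticanonical cone.

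\subsection*{Structure of the paper}
Section~\ref{sec:prel} collects the definitions and the results that we quote.
In Section~\ref{sec:degree}, we bound the degree of a smooth fiber.
In Section~\ref{sec:form}, we construct the pluricanonical form.
In Section~\ref{sec:denom}, we bound the denominators by means of its periods.
Finally, Section~\ref{sec:ex} contains the examples and the proofs of the theorems above.

\section{Preliminaries}\label{sec:prel}

All varieties are quasi-projective over $\cc$.
We write $A_X(w)$ for the log discrepancy of a divisorial valuation $w$ over $X$.
A \emph{sub-pair} is a pair whose boundary may have negative coefficients.
We abbreviate simple normal crossing to \emph{snc}.

\subsection{Fano fibrations and discriminants}
In this subsection, we define the numbers $a_\pi(D)$ and relate them to the singularities of the base.

\begin{definition}\label{def:disc}
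A \emph{Fano fibration} is a projective morphism $\pi\colon X\to Z$ with $\pi_*\oo_X=\oo_Z$ and $\dim X>\dim Z>0$, such that $X$ is klt and $-K_X$ is ample over $Z$.
For a prime divisor $D$ over $Z$, we set
\[
a_\pi(D):=\inf_P \frac{A_X(\ord_P)}{m_P}.
\]
Here, $P$ runs over the prime divisors over $X$ for which $\ord_P$ restricts to a positive multiple $m_P\ord_D$ on $\cc(Z)$.
\end{definition}

\begin{notation}\label{not:res}
Given $D$, we choose a projective resolution $Z'\to Z$ on which $D$ is a divisor.
We choose a projective resolution $\mu\colon\widetilde X\to X$ such that $g\colon\widetilde X\to Z'$ is a morphism and ${\rm Exc}(\mu)\cup g^{-1}(D)$ is an snc divisor.
If the general fiber of $\pi$ is smooth, we take $\mu$ to be an isomorphism over it.
We write $K_{\widetilde X}=\mu^*K_X+\widetilde E$.
Then $a_\pi(D)$ is the largest $c$ for which $-\widetilde E+cg^*D$ has coefficients at most one over the generic point of $D$.
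In particular, it is a positive rational number.
\end{notation}

The following consequence of the canonical bundle formula is standard.

\begin{lemma}\label{lem:base}
If $K_Z$ is $\qq$-Cartier, then $A_Z(\ord_D)\geq a_\pi(D)$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is affine.
Let $mB$ be a general member of a free system $|-mK_X|$ with $m\geq2$.
Then $(X,B)$ is klt and $K_X+B\sim_\qq0$.
By Bertini's theorem on $\widetilde X$, adding $B$ does not change the threshold over $D$.
By~\cite[Theorem 0.2]{Amb04}, on a high enough resolution $q\colon Z''\to Z$ we have
\[
K_{Z''}+B_{Z''}+M_{Z''}=q^*(K_Z+B_Z+M_Z).
\]
Here, $M_{Z''}$ is nef over $Z$, the divisor $B_Z$ is effective, and $D$ has coefficient $1-a_\pi(D)$ in $B_{Z''}$.
By the negativity lemma, $\Gamma=q^*(B_Z+M_Z)-M_{Z''}$ is effective.
Since $K_{Z''}+B_{Z''}-\Gamma=q^*K_Z$, the claim follows.
\end{proof}

\subsection{Log canonical thresholds}
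In this subsection, we recall two inequalities for thresholds of ideals.

\begin{lemma}\label{lem:lct}
Let $x\in C$ be a klt singularity, and let $\mathfrak a,\mathfrak b\subseteq\mathfrak m_x$ be nonzero ideals.
\begin{enumerate}
\item We have $\lct_x(\mathfrak a+\mathfrak b)\leq\lct_x(\mathfrak a)+\lct_x(\mathfrak b)$.
\item If $x$ is a smooth point, then $\lct_x(\mathfrak a)\geq1/\ord_x(\mathfrak a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The summation formula~\cite{Tak06,JM08} states that
$\mathcal J((\mathfrak a+\mathfrak b)^\gamma)=\sum_{\alpha+\beta=\gamma}\mathcal J(\mathfrak a^\alpha\mathfrak b^\beta)$.
For $\gamma=\lct_x(\mathfrak a)+\lct_x(\mathfrak b)$, every summand is contained in $\mathfrak m_x$.
This gives (1).
For (2), see~\cite[Proposition 9.5.13]{Laz04}.
\end{proof}

\subsection{Vanishing and effective freeness}
In this subsection, we recall the positivity results that we need.
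The first one is Koll\'ar's vanishing theorem, in the form due to Ambro and Fujino.

\begin{theorem}[{\cite[Theorem 6.3]{Fuj11}}]\label{thm:van}
Let $\rho\colon Y\to X'$ and $X'\to T$ be projective morphisms, with $Y$ smooth and $T$ affine.
Let $\Delta$ be an snc $\qq$-divisor on $Y$ with coefficients in $[0,1]$.
Let $Q$ be a Cartier divisor such that $Q-(K_Y+\Delta)$ is $\qq$-linearly equivalent to the pull-back of an ample $\qq$-divisor on $X'$.
Then $H^i(X',\rho_*\oo_Y(Q))=0$ for $i>0$.
\end{theorem}

\begin{lemma}\label{lem:free}
Let $F$ be a klt Fano variety of dimension $d$, and let $H=-K_F$.
Assume that $rH$ is Cartier, and set $b=rd(d+1)/2$.
Then $|bH|$ is free.
Moreover, $mH$ is very ample for every multiple $m$ of $r$ with $m\geq(d+1)b$.
\end{lemma}

\begin{proof}
We use the Angehrn--Siu theorem~\cite{AS95} in its klt form~\cite[Theorem 5.8]{Kol97}.
It says that a Cartier divisor $K_F+Q$ is free if $Q$ is ample and $Q^e\cdot S>\binom{d+1}{2}^e$ for every subvariety $S$ of dimension $e>0$.
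This holds for $Q=(b+1)H$, since $H^e\cdot S\geq r^{-e}$.
By Kawamata--Viehweg vanishing, $(m-b)H$ is $0$-regular with respect to the free ample divisor $bH$.
Hence, $mH$ is very ample by~\cite[Example 1.8.22]{Laz04}.
\end{proof}

\subsection{Periods}
In this subsection, we introduce the invariant that controls denominators.

\begin{definition}
Let $W$ be a smooth projective variety of dimension $d$, and let $\eta$ be a holomorphic $d$-form on $W$.
The \emph{rank} $\rk(\eta)$ is the dimension of the $\qq$-vector space of periods $\int_\gamma\eta$, where $\gamma\in H_d(W,\qq)$.
\end{definition}

\begin{lemma}\label{lem:rank}
We have $\rk(\eta)\leq b_d(U)$ for every smooth variety $U$ birational to $W$.
\end{lemma}

\begin{proof}
First, let $U\subseteq W$ be a dense open subset.
The kernel $K$ of $H^d(W,\qq)\to H^d(U,\qq)$ is a Hodge substructure with $K^{d,0}=0$~\cite{Del71}.
Choose a complementary Hodge substructure $K'$.
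Then $[\eta]\in K'_\cc$ and $K'$ injects into $H^d(U,\qq)$.
So every rational linear form on $K'$ is given by a cycle in $U$.
Thus, $\eta$ has the same periods on $U$ and on $W$.
In particular, the rank is a birational invariant.
For arbitrary $U$, we apply this to a smooth projective compactification of $U$.
\end{proof}

\section{The degree of a smooth fiber}\label{sec:degree}

In this section, we bound the degree of a Fano manifold.
We compare the threshold and the colength of an ideal on the anticanonical cone.
This comparison, and the use of the summation formula in it, come from the theory of normalized volumes (see~\cite{Liu18,XZ21}).

\begin{proposition}\label{prop:degree}
Let $F$ be a smooth Fano variety of dimension $d$.
Then $(-K_F)^d\leq(d+1)^{4d^2+2d}$.
\end{proposition}

\begin{proof}
Let $H=-K_F$ and $k=d(d+1)^2/2$.
By Lemma~\ref{lem:free}, $mH$ is very ample for $m\geq k$.
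For such $m$, it is a sum of $\lfloor m/k\rfloor$ very ample divisors, so it separates $\lfloor m/k\rfloor$-jets at every point.
Let $R=\bigoplus_{m\geq0}H^0(F,mH)$, and let $x$ be the vertex of $C=\Spec R$.
The total space $\widetilde C$ of $\omega_F$ is a crepant resolution of $C$.
In particular, $C$ is klt.

Let $0\neq f\in R_e$ with $e\geq1$, and let $\lambda=\lct(F,\divv f)$.
We claim that
\begin{equation}\label{eq:alpha}
\lambda e\geq(d+1)^{-(d+2)}(k+1)^{-d}.
\end{equation}
Choose $p\in F$ with $f(p)\neq0$.
For $j$ large and divisible, consider the ideals
\[
J=\bigoplus_{m\geq0}H^0(F,\oo_F(mH)\otimes\mathfrak m_p^j)
\quad\text{and}\quad
\mathfrak a=J+(f^{\lambda j}).
\]
The Hilbert function of $R/J$ is eventually equal to $\binom{j+d-1}{d}$, and $f$ is a nonzerodivisor on $R/J$.
Hence,
\begin{equation}\label{eq:upper}
\dim R/\mathfrak a=\lambda je\binom{j+d-1}{d}=(1+o(1))\,\lambda e\,\frac{j^{d+1}}{d!}.
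\end{equation}

The ideal $J$ vanishes to order $j$ along the ray over $p$, which has codimension $d$.
So $\lct_x(J)\leq d/j$.
Similarly, $\lct_x(f^{\lambda j})\leq1/j$, because $x$ lies in the closure of every ray.
By Lemma~\ref{lem:lct}(1), we get $\lct_x(\mathfrak a)\leq1/q$, where $q=j/(d+1)$.
Since $\widetilde C\to C$ is crepant, Lemma~\ref{lem:lct}(2) gives a point $y$ of the zero section with $\mathfrak a\oo_{\widetilde C,y}\subseteq\mathfrak m_y^q$.

In local coordinates at $y$, a section $s\in R_m$ is the function $s(z_1,\dots,z_d)v^m$, where $v$ is the fiber coordinate.
By jet separation, the dimension of the image of $R$ in $\oo_{\widetilde C,y}/\mathfrak m_y^q$ is at least the number of monomials $z^\beta v^m$ with
\[
m\geq k,\qquad k|\beta|\leq m,\qquad m+|\beta|<q.
\]
Counting these monomials, we obtain
\[
\dim R/\mathfrak a\geq(1+o(1))\frac{q^{d+1}}{(d+1)!\,(k+1)^d}.
\]
Together with~\eqref{eq:upper}, this proves~\eqref{eq:alpha}.

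Now let $\gamma>0$ with $\gamma^d<H^d$.
For $e$ large, a dimension count gives $0\neq f\in R_e$ with multiplicity at least $\gamma e$ at a given point.
Then $\lambda e\leq d/\gamma$.
Since $k+1\leq(d+1)^3/2$ and $d\leq2^d$, inequality~\eqref{eq:alpha} yields $\gamma\leq(d+1)^{4d+2}$.
This finishes the proof.
\end{proof}

\section{Pluricanonical forms computing the discriminant}\label{sec:form}

In this section, we show that $a_\pi(D)$ is computed by a pluricanonical form of bounded weight.
In Subsection~\ref{subsec:curve}, we reduce to a family over a curve.
In Subsection~\ref{subsec:form}, we construct the form.
Here and in Section~\ref{sec:denom}, we fix a Fano fibration $\pi\colon X\to Z$ of relative dimension $d$ with $rK_X$ Cartier, and a prime divisor $D$ over $Z$.
We set
\[
c:=a_\pi(D)\quad\text{and}\quad M:=r(d+2)!.
\]

\subsection{Reduction to a curve}\label{subsec:curve}
In this subsection, we restrict the fibration to a curve transversal to $D$.

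\begin{lemma}\label{lem:curve}
There exist a smooth affine curve $T$, a function $t$ on $T$ whose divisor is a reduced point $o$, projective surjective morphisms of varieties
\[
Y\xrightarrow{\ \rho\ }X'\longrightarrow T
\]
with $Y$ smooth and $\rho$ birational, and a $\qq$-divisor $E$ on $Y$, satisfying the following.
Write $Y_o=\divv_Y(t)$, $L=E-K_Y$, and $B=-E+cY_o$.
\begin{enumerate}
\item The divisor $rE$ is integral, and $\oo_Y(rL)$ is the pull-back of an ample line bundle on $X'$.
\item The union of the supports of $E$ and $Y_o$ is snc. The coefficients of $B$ are at most one. They are less than one outside $Y_o$, and some component of $Y_o$ has coefficient one.
\item Over $T\setminus\{o\}$, the variety $X'$ is normal, its fibers $F_t$ are general fibers of $\pi$, the divisor $E$ is $\rho$-exceptional, and $ML$ is globally generated.
\item If the general fiber of $\pi$ is smooth, then $\rho$ is an isomorphism over $T\setminus\{o\}$.
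\end{enumerate}
\end{lemma}

\begin{proof}
We use Notation~\ref{not:res}.
Let $T\subseteq Z'$ be a general complete intersection curve, and let $o\in T\cap D$.
Let $Y=g^{-1}(T)$ and $E=\widetilde E|_Y$.
Let $X'$ be the image of $Y$ in $X\times_ZT$.
We shrink $T$ around $o$ whenever needed.

By Bertini's theorem, $Y$ is a smooth variety and the snc divisor of Notation~\ref{not:res} restricts to an snc divisor on $Y$.
As $o$ is a general point of $D$, the components of $g^*D$ that meet $Y$ are those that dominate $D$.
This gives (2).
By adjunction, $\omega_Y\cong\omega_{\widetilde X}|_Y$ after shrinking $T$.
Hence, $\oo_Y(rL)$ is the pull-back of $\oo_X(-rK_X)$, which gives (1).
A general point of $T$ maps to a general point of $Z$.
Moreover, $|-MK_{F_t}|$ is free by Lemma~\ref{lem:free}.
So (3) and (4) hold after shrinking $T$ once more.
\end{proof}

If $D$ is exceptional over $Z$, then $B$ may have very negative coefficients along divisors that $\rho$ does not contract.
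So we cannot apply effective freeness on $X'$.
This is why we allow poles in the next subsection.

\subsection{Construction of the form}\label{subsec:form}
In this subsection, we prove the main technical result of the article.
To produce sections, we use that a Hilbert polynomial has few roots, as in~\cite{Kol93}.

\begin{theorem}\label{thm:form}
In the setting of Lemma~\ref{lem:curve}, there exist a projective resolution $Y'\to Y$, which is an isomorphism outside $Y_o$, and a rational $M$-canonical form $\Omega$ on $Y'$ such that the divisor
\[
c\divv_{Y'}(t)-\tfrac1M\divv_{Y'}(\Omega)
\]
has the following properties:
\begin{enumerate}
\item together with the fiber over $o$, it has snc support,
\item its coefficients in the fiber over $o$ are at most one, and one of them equals one, and
\item outside this fiber, it equals $-E+\frac1M\Sigma$, where $\Sigma$ is the divisor of $\Omega^{-1}$ regarded as a section of $\oo_Y(ML)$, and $\Sigma$ is effective and smooth.
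\end{enumerate}
\end{theorem}

\begin{proof}
For a divisorial valuation $w$ over $Y$, let $A(w)\geq0$ be its log discrepancy with respect to the sub-pair $(Y,B)$.
Let $I=\{2r,3r,\dots,(d+2)r,M\}$.
Every $m\in I$ divides $M$ and is at least two.
For $m\in I$, we define
\[
\Lambda_m:=\{s\in H^0(Y\setminus Y_o,mL)\mid w(s)\geq-2A(w)\text{ for all }w\}.
\]
Here, $w(s)$ is the order of $s$ as a rational section of the line bundle $\oo_Y(mL)$.
The set $\Lambda_m$ is an $\oo(T)$-module containing $H^0(Y,mL)$.
Its elements have bounded poles along $Y_o$, so it is finitely generated.

Choose finitely many generators $s$ of each $\Lambda_m$.
Let $\mathcal V$ be the $\cc$-span of all the powers $s^{M/m}$.
This is a space of rational sections of $\oo_Y(ML)$.
Since $M\in I$, it generates this line bundle outside $Y_o$.
Let $Y'\to Y$ be a log resolution of $B$, $Y_o$, and the fractional base ideal of $\mathcal V$, which is an isomorphism outside $Y_o$.
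We keep writing $L$ and $\rho$ on $Y'$, and we let $K_{Y'}+B'$ be the pull-back of $K_Y+B$.
Note that $K_{Y'}+B'\sim_\qq-L$.
The base ideal becomes $\oo_{Y'}(-G)$ for a divisor $G$ supported over $o$, and $ML-G$ is free.
For every $w$, we have
\begin{equation}\label{eq:G}
w(G)=\min\left\{\tfrac Mm\,w(s)\ \middle|\ m\in I,\ s\in\Lambda_m\right\}\geq-MA(w).
\end{equation}

\medskip
\textbf{Claim:} The coefficients of $B'+\frac1MG$ are at most one.

\begin{proof}[Proof of the Claim]
Assume otherwise.
Let $\tau\in[0,1)$ be the largest number for which $B_\tau:=B'+\frac\tau MG$ has coefficients at most one.
Let $\Theta$ be the sum of the components of $B_\tau$ with coefficient one.
By the maximality of $\tau$, some component $S$ of $\Theta$ satisfies $\ord_S(G)>0$.
In particular, $S$ lies over $o$.
We set
\[
P:=\Theta-\lfloor B_\tau\rfloor
\quad\text{and}\quad
\Delta:=B_\tau+P=\Theta+\{B_\tau\}.
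\]
The divisor $P$ is effective and does not contain $S$.
Outside the fiber over $o$, it equals $\lceil E\rceil$.
Both $\Delta$ and $\Delta-S$ are snc divisors with coefficients in $[0,1]$.

Let $\Sigma_0\in|ML-G|$ be general.
For every multiple $m\geq0$ of $r$, we have
\[
mL+P-\left(K_{Y'}+\Delta+\tfrac\tau M\Sigma_0\right)\sim_\qq(m+1-\tau)L.
\]
The same holds if we replace $P$ and $\Delta$ with $P-S$ and $\Delta-S$.
By Theorem~\ref{thm:van}, the sheaves $\rho_*\oo_{Y'}(mL+P)$ and $\rho_*\oo_{Y'}(mL+P-S)$ have no higher cohomology.
Consider the quotient
\[
\mathcal G:=\rho_*\oo_{Y'}(P)\big/\rho_*\oo_{Y'}(P-S).
\]
It is nonzero, because the constant function $1$ has nonzero image in it.
It is supported on $\rho(S)$, which is projective of dimension at most $d$.
By the vanishing above, the dimension of
\[
H^0(Y',mL+P)\big/H^0(Y',mL+P-S)
\]
is the value at $m/r$ of the Hilbert polynomial of $\mathcal G$.
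This polynomial is nonzero and has at most $d$ roots.
Hence, for some $m\in\{2r,\dots,(d+2)r\}$ there is $s\in H^0(Y',mL+P)$ with $\ord_S(s)=0$.

We show that $s\in\Lambda_m$.
Over $T\setminus\{o\}$, the poles of $s$ are $\rho$-exceptional and $X'$ is normal.
So $s$ is a regular section of $\oo_Y(mL)$ there.
Since $(Y',B_\tau+P)$ is log canonical, $w(P)$ is at most the log discrepancy of $w$ with respect to $(Y',B_\tau)$.
By~\eqref{eq:G}, we obtain
\[
w(s)\geq-w(P)\geq-A(w)+\tfrac\tau M\,w(G)\geq-(1+\tau)A(w)\geq-2A(w).
\]
Thus $s\in\Lambda_m$.
Now~\eqref{eq:G} gives $\ord_S(G)\leq0$, which contradicts the choice of $S$.
\end{proof}

Let $\sigma\in\mathcal V$ be general.
Its divisor on $Y'$ is $G+\Sigma$, where $\Sigma$ is a general member of a free linear system.
As $\oo_Y(ML)=\oo_Y(ME)\otimes\omega_Y^{-M}$, the inverse $\Omega:=\sigma^{-1}$ is a rational $M$-canonical form.
It satisfies
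\[
c\divv_{Y'}(t)-\tfrac1M\divv_{Y'}(\Omega)=B'+\tfrac1MG+\tfrac1M\Sigma.
\]
Properties (1) and (3) follow from Bertini's theorem.
By the Claim, the coefficients over $o$ are at most one.
Finally, let $S_0$ be a component of $Y_o$ with coefficient one in $B$.
Then $A(\ord_{S_0})=0$, so $\ord_{S_0}(G)\geq0$ by~\eqref{eq:G}.
Hence, the coefficient of $S_0$ is still one.
\end{proof}

\section{Boundedness of the denominators}\label{sec:denom}

In this section, we bound the denominator of $c$.
In Subsection~\ref{subsec:mono}, we show that $e^{2\pi ic}$ is a monodromy eigenvalue of a cyclic cover.
In Subsection~\ref{subsec:rank}, we bound the rank of the local system on which it occurs.

\begin{notation}\label{not:cover}
Let $\Omega$ be the form of Theorem~\ref{thm:form}.
For general $t$, the inverse of $\Omega/(dt)^M$ is a section $\sigma_t\in H^0(F_t,-MK_{F_t})$.
Its divisor is reduced and nonzero, and it is smooth if $F_t$ is smooth.
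Let $W$ be a projective resolution of the cyclic cover of $Y'$ obtained by extracting an $M$-th root $\omega$ of $\Omega$.
Its general fiber $W_t$ is birational to the cover of $F_t$ given by an $M$-th root of $\sigma_t$, so it is irreducible.
We set $\eta_t:=(\omega/dt)|_{W_t}$.
The coefficients of $-E+\frac1M\Sigma$ are less than one.
Hence, the $d$-form $\eta_t$ is square integrable, and so it is holomorphic.
We write $h:=\rk(\eta_t)$ for very general $t$.
\end{notation}

\subsection{Monodromy of the periods}\label{subsec:mono}
In this subsection, we prove a variant of the argument of Fujino and Mori~\cite[Section 3]{FM00}.
The fibers $W_t$ need not be Calabi--Yau, so we follow the single form $\eta_t$.

\begin{proposition}\label{prop:mono}
The denominator of $c$ is at most $2h^2$.
\end{proposition}

\begin{proof}
We work over a small disc with coordinate $t$.
Let $\|\eta_t\|^2=\int_{W_t}|\eta_t\wedge\overline{\eta_t}|$.
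Up to a positive constant, the integral of $|t|^{-2\lambda}\|\eta_t\|^2$ over the disc is the integral of $|t|^{-2\lambda}|\Omega|^{2/M}$ over its preimage in $Y'$.
By Theorem~\ref{thm:form}, we conclude that
\begin{equation}\label{eq:int}
|t|^{-2\lambda}\|\eta_t\|^2\text{ is integrable near }o\text{ if and only if }\lambda<c.
\end{equation}

Let $\mathcal P$ be the $\qq$-vector space of the functions $t\mapsto\int_{\gamma(t)}\eta_t$ on the universal cover of the punctured disc.
Here, $\gamma(t)$ is a flat family of rational $d$-cycles.
The nonzero elements of $\mathcal P$ have only countably many zeros in total, so $\dim_\qq\mathcal P=h$.
The monodromy acts $\qq$-linearly on $\mathcal P$, and its eigenvalues are roots of unity.
By the regularity of the Gauss--Manin connection~\cite{Del70}, every element of $\mathcal P$ has a convergent expansion
\[
\sum_{\alpha,j}u_{\alpha,j}\,t^\alpha(\log t)^j.
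\]
In this sum, $j$ is bounded, the rational numbers $\alpha$ are bounded from below, and each $e^{2\pi i\alpha}$ is an eigenvalue of the monodromy on $\mathcal P$.

By Poincar\'e duality, $\|\eta_t\|^2$ is a Hermitian form with constant coefficients in the periods.
Write $t=|t|e^{i\vartheta}$.
Taking the leading term of the expansion, we get
\[
\|\eta_t\|^2=|t|^{\kappa}\,\bigl|\log|t|\bigr|^{j}\,(\psi(\vartheta)+o(1)),
\]
locally uniformly in $\vartheta\in\mathbb R$.
The function $\psi$ is not identically zero.
It is a finite sum of terms $p_{\alpha\beta}(\vartheta)e^{i(\alpha-\beta)\vartheta}$, where the $p_{\alpha\beta}$ are polynomials and $\alpha,\beta$ are exponents as above with $\alpha+\beta=\kappa$.
Since $\psi$ is $2\pi$-periodic, it is a trigonometric polynomial.
Since it is nonnegative, its constant term is positive.
Hence, a term with $\alpha=\beta$ occurs, and $\kappa=2\alpha$.
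By~\eqref{eq:int}, we have $c=\alpha+1$.

Let $n$ be the denominator of $c$.
We have shown that a primitive $n$-th root of unity is an eigenvalue of a rational $h\times h$ matrix.
So Euler's function satisfies $\varphi(n)\leq h$.
The statement follows from $\varphi(n)\geq\sqrt{n/2}$.
\end{proof}

\subsection{The rank of the form}\label{subsec:rank}
In this subsection, we bound $h$.
We fix a very general $t$ and write $F=F_t$, $H=-K_F$, and $V=H^d$.
We will use that $M\leq r(d+1)^{d+2}$.

\begin{proposition}\label{prop:smooth}
If $F$ is smooth, then $h\leq r^{d+1}(d+1)^{d^2+4d+2}\,V$.
\end{proposition}

\begin{proof}
Let $\nu\colon\widehat F\to F$ be the cover $\{y^M=\sigma_t\}$ in the total space of $\oo_F(H)$.
It is smooth and birational to $W_t$, and $K_{\widehat F}\sim(M-2)\nu^*H$.
Let $k=d(d+1)^2/2$.
By Lemma~\ref{lem:free}, both $kH$ and $(k+1)H$ are very ample.
The sections in $H^0(F,(k+1)H)\oplus yH^0(F,kH)$ embed $\widehat F$.
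So $Q=(k+1)\nu^*H$ is very ample.

Take a Lefschetz pencil in $|Q|$, and let $U$ be the complement of a smooth member.
Up to homotopy, $U$ is obtained from a smooth affine variety of dimension $d-1$ by attaching one $d$-cell for each singular member (see, e.g.,~\cite[Chapter 2]{Voi03}).
Hence, $b_d(U)$ is at most the number of singular members.
This number is $c_d(J)$, where $J$ is the bundle of $1$-jets of $\oo(Q)$.
As $J$ is globally generated, we have $c_d(J)\leq c_1(J)^d$ by~\cite[Corollary 2.6]{DPS94}.
By Lemma~\ref{lem:rank}, we get
\[
h\leq(K_{\widehat F}+(d+1)Q)^d=M\bigl(M-2+(d+1)(k+1)\bigr)^dV.
\]
Both $M$ and $(d+1)(k+1)$ are at most $\frac12r(d+1)^{d+3}$.
This gives the stated bound.
\end{proof}

\begin{proposition}\label{prop:singular}
In general, $2h^2\leq\left(r^{d+1}(d+1)^{5d+2}\,V\right)^{4d+8}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:free}, the divisor $Q=\frac12rd(d+1)^2H$ is very ample.
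Choose sections $x_0,\dots,x_d$ of $\oo_F(Q)$ that define a finite morphism $F\to\pp^d$.
Let $Q_0=\divv(x_0)$, and let $\theta$ be the wedge product of the differentials of $x_1/x_0,\dots,x_d/x_0$.
Then $\divv(\theta)\geq-(d+1)Q_0$.
The function field of $W_t$ is obtained from $\cc(F)$ by adjoining an $M$-th root $u$ of the rational function $\sigma_t\theta^M$.
Let $\nu\colon\widehat F\to F$ be the normalization in this field.
We have $\divv(u)\geq-(d+1)\nu^*Q_0$.
Hence, $|(d+1)\nu^*Q|$ defines a birational morphism.
By a general projection, $W_t$ is birational to a hypersurface $\{p=0\}\subseteq\cc^{d+1}$ of degree
\[
e\leq M(d+1)^dQ^d\leq\tfrac12r^{d+1}(d+1)^{5d+2}\,V.
\]
Choose a nonzero partial derivative $\partial_ip$.
The variety $U=\{p=0,\ z\,\partial_ip=1\}\subseteq\cc^{d+2}$ is smooth and birational to $W_t$.
By~\cite{Mil64}, the sum of the Betti numbers of a subset of $\mathbb R^n$ defined by equations of degree at most $e$ is at most $e(2e-1)^{n-1}$.
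By Lemma~\ref{lem:rank}, we get $h\leq\frac12(2e)^{2d+4}$.
This finishes the proof.
\end{proof}

\section{Examples and proofs of the theorems}\label{sec:ex}

In this section, we construct Fano fibrations with large denominators.
In Subsection~\ref{subsec:blowup}, we realize thresholds of divisors on a Fano manifold as discriminants.
In Subsection~\ref{subsec:tower}, we exhibit thresholds with large denominators.
In Subsection~\ref{subsec:proofs}, we prove the theorems of the introduction.

\subsection{Thresholds as discriminants}\label{subsec:blowup}
In this subsection, $F$ is a Fano manifold and $L$ is a free divisor on $F$ such that $-K_F-L$ is ample.
We fix a nonzero section $\sigma_0\in\mathcal S:=H^0(F,L)$ with $\lambda:=\lct(F,\divv\sigma_0)\leq1$.

\begin{lemma}\label{lem:blowup}
There are Fano fibrations with general fiber $F$ of the following two kinds:
\begin{enumerate}
\item $\pi\colon X\to Z$ with $X$ and $Z$ smooth, and $a_\pi(D)=\dim Z-1+\lambda$ for some $D$ over $Z$, and
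\item $\pi\colon X\to\mathbb A^1$ with $K_X$ Cartier and $a_\pi(0)=\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a smooth variety, and let $t$ be the coordinate of $\mathbb A^1$.
On $F\times\mathbb A^1\times U$, the divisor $\divv(t)+\lambda\divv(\sigma_0)$ is log canonical.
Hence, every divisorial valuation $w$ satisfies
\begin{equation}\label{eq:blowup}
A_{F\times\mathbb A^1\times U}(w)-\min\{w(t),w(\sigma_0)\}\geq\lambda\,w(t).
\end{equation}
Let $P$ be a divisor over $F$ that computes $\lambda$.
Equality holds in~\eqref{eq:blowup} for the monomial valuation along $P\times\{0\}\times U$ with weight $1$ on $P$ and weight $\ord_P(\sigma_0)$ on $t$.

We prove (1).
Let $Z=\mathbb A^1\times\mathcal S$.
Let $X$ be the blow-up of $F\times Z$ along
\[
\{(x,t,\sigma)\mid t=0,\ \sigma(x)=0\},
\]
and let $E$ be the exceptional divisor.
The center is smooth of codimension two, since $L$ is free.
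The divisor $L-E$ is free and ample over $F\times Z$.
So $-K_X=(-K_F-L)+(L-E)$ is ample over $Z$.
Let $D$ be the exceptional divisor of the blow-up of $(0,\sigma_0)\in Z$.
We use the chart $\mathbb A^1\times\mathcal S$ given by $\sigma=\sigma_0+t\sigma_1$.
There, $D=\{t=0\}$ and the ideal of the center becomes $(t,\sigma_0)$.
So for $w$ dominating $D$, we have
\[
A_X(w)=A_{F\times\mathbb A^1\times\mathcal S}(w)+(\dim Z-1)w(t)-\min\{w(t),w(\sigma_0)\},
\]
where the first log discrepancy on the right is computed on this chart.
Thus, (1) follows from~\eqref{eq:blowup}.

We prove (2).
Let $X$ be the blow-up of $F\times\mathbb A^1$ along the ideal $(t,\sigma_0)$, and let $\oo_X(-E)=(t,\sigma_0)\oo_X$.
Locally, $X$ is a hypersurface $ty=\sigma_0$ or $t=\sigma_0y$.
So it is normal and Gorenstein.
By adjunction, $-K_X=-K_F-E$, which is ample over $\mathbb A^1$ as before.
Taking $U$ to be a point, the left side of~\eqref{eq:blowup} equals $A_X(w)$.
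As $X$ is smooth outside $\{t=0\}$, it is klt and $a_\pi(0)=\lambda$.
\end{proof}

\subsection{Thresholds with large denominators}\label{subsec:tower}
In this subsection, we use towers of projective bundles.
Debarre used such towers to construct Fano manifolds of large degree~\cite[Chapter 5]{Deb01}.

\begin{example}\label{ex:tower}
Let $F_0$ be a point and $\xi_0=0$.
Let $F_j=\pp(\oo\oplus\oo\oplus\oo(2\xi_{j-1}))$ be the bundle of one-dimensional quotients over $F_{j-1}$, with tautological class $\xi_j$.
The third summand defines a $\pp^1$-subbundle $D_j\sim\xi_j-2\xi_{j-1}$.
We pull everything back to $F_s$, which has dimension $2s$.
The classes $\xi_1,\dots,\xi_s$ are free, and their sum is ample.
The divisor $D_1+\dots+D_s$ is snc, and its components have a common point.
We have
\[
-K_{F_s}=\xi_1+\dots+\xi_{s-1}+3\xi_s.
\]
So $F_s$ and $L:=\xi_s$ satisfy the assumptions of Subsection~\ref{subsec:blowup}.
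If $e_s=1$ and $0\leq e_j\leq2e_{j+1}$ for $j<s$, then
\begin{equation}\label{eq:free}
L-\sum_je_jD_j\sim\sum_{j<s}(2e_{j+1}-e_j)\xi_j
\end{equation}
is free.
In particular, $\sum_j2^{s-j}D_j$ is a member of $|L|$ with log canonical threshold $2^{1-s}$.
\end{example}

\begin{example}\label{ex:denom}
In the previous example, let $s=2k+1$ with $k\geq1$, and let $e_j=\min\{2^{s-j},2^k\}$.
For $1\leq i\leq k$, choose a prime $p_i$ with $2^{i-1}<p_i\leq2^i$.
By~\eqref{eq:free}, each divisor $L-\sum_je_jD_j-p_iD_i$ is free.
Hence, $|L|$ has a subsystem with base ideal
\[
\mathfrak a=x_1^{e_1}\cdots x_s^{e_s}\,(x_1^{p_1},\dots,x_k^{p_k}),
\]
where $x_j$ is a local equation of $D_j$.
Write $\sum_i1/p_i=p/q$ with $q=p_1\cdots p_k$.
The integers $p$ and $q$ are coprime.
The threshold of $\mathfrak a$ is computed by monomial valuations, so
\[
\frac1{\lct(\mathfrak a)}=\max\Bigl\{\sum_je_jv_j+\min_{i\leq k}p_iv_i\ \Big|\ v_j\geq0,\ \sum_jv_j=1\Bigr\}=2^k+\frac qp.
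\]
The maximum is attained at $v_i=q/(pp_i)$ for $i\leq k$ and $v_j=0$ for $j>k$.
Since $\lct(\mathfrak a)<1$, a general member of the subsystem has the same threshold $\lambda=p/(2^kp+q)$.
This fraction is reduced, and its denominator is larger than $q\geq2^{k(k-1)/2}$.
\end{example}

\subsection{Proof of the theorems}\label{subsec:proofs}
In this subsection, we put the previous results together.

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Propositions~\ref{prop:degree} and~\ref{prop:smooth}, we have $h\leq r^{d+1}(d+1)^{5d^2+6d+2}$.
By Proposition~\ref{prop:mono}, the denominator of $a_\pi(D)$ is at most
\[
2h^2\leq r^{2d+2}(d+1)^{10d^2+12d+5}\leq N(d,r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Statement (1) follows from Theorem~\ref{thm2}.
Statement (2) follows from (1) and Lemma~\ref{lem:base}.
For (3), let $P\subset X$ be a prime divisor that dominates a prime divisor $D\subset Z$.
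Then $A_X(\ord_P)=1$, so $m_P\leq1/a_\pi(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The bound for the denominators follows from Propositions~\ref{prop:mono} and~\ref{prop:singular}.
The remaining statements follow as in the proof of Theorem~\ref{thm1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
We may replace $F_s$ with its product with a projective space and pull back $L$.
This preserves the assumptions of Subsection~\ref{subsec:blowup} and the threshold $\lambda$.
For (1), we apply Lemma~\ref{lem:blowup}(1) to Example~\ref{ex:denom} with $k=\lfloor(d-2)/4\rfloor$.
Then $k(k-1)/2\geq(d-9)^2/32$.
The last assertion of (1) follows by comparing with Theorem~\ref{thm2}.
For (2), we apply Lemma~\ref{lem:blowup}(2) to Example~\ref{ex:tower} with $s=\lfloor d/2\rfloor$.
\end{proof}

\end{document}
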